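\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newcommand{\Lw}{\mathcal{L}_{\varphi}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator*{\res}{res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title[Summability of $K$-homology]{Summability of $K$-homology in weak operator ideals}
\author{Claude}
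\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $K$-homology classes need not be $\theta$-summable. In fact, we construct a finitely generated $C^*$-algebra which has, for every ideal strictly smaller than the compact operators, a class that is not summable in that ideal on any dense subalgebra. For unital Kirchberg algebras we prove the opposite extreme, without the universal coefficient theorem. Every class is represented by a spectral triple of logarithmic growth whose phase has finite rank commutators and whose Chern character is a single residue. The mechanism behind the first result also produces a separable type~I $C^*$-algebra that does not have locally finite nuclear dimension.
\end{abstract}

\maketitle

\section{Introduction}

Formulas that compute an index by traces, residues or heat kernels start from a cycle whose commutators lie in a prescribed ideal of compact operators. The definition of $K$-homology asks only that the commutators be compact. The summability problem is to decide whether a given class has a representative to which such formulas apply.

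\subsection*{Background}
Write $\mu(k,T)$, $k\geq 0$, for the singular values of a compact operator $T$. For a positive function $\varphi$ that decreases to zero and satisfies $\sup_t\varphi(t)/\varphi(2t)<\infty$, the \emph{weak ideal} $\Lw$ consists of the operators with $\mu(k,T)=O(\varphi(k))$.

Let $A$ be a separable $C^*$-algebra and $\cJ$ an ideal of compact operators. A class in $K^*(A)$ is \emph{$\cJ$-summable} if it is represented by a Fredholm module $(\pi,\cH,F)$ for which
$$\{a\in A:\ [F,\pi(a)]\in\cJ\}$$
is dense in $A$. Both the representative and the dense subalgebra may be chosen freely. Each class is $\Lw$-summable for some $\varphi$, since countably many compact operators lie in a common weak ideal. The question is whether $\varphi$ can be prescribed.

Finite summability, where $\cJ$ is a Schatten ideal, is the setting of the local index formula \cite{CM}. For spectral triples it is a severe restriction.

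\begin{thm}[Connes \cite{C89}]
\label{connes}
A unital $C^*$-algebra that carries a finitely summable spectral triple, with a nonzero unital representation, has a tracial state.
\end{thm}

For infinite-dimensional situations Connes introduced \emph{$\theta$-summability} \cite{C88}, \cite[IV.8]{C94}. For Fredholm modules this is $\Lw$-summability with $\varphi(t)=\log^{-1/2}(\e+t)$. For spectral triples it is the condition $\Tr(\e^{-tD^2})<\infty$. It is the hypothesis under which the entire Chern character of \cite{C88} and the JLO cocycle \cite{JLO} are defined.

\subsection*{Recent developments}
Finitely summable Fredholm modules are known to exhaust the $K$-homology of AF algebras \cite{Rave}, the odd $K$-homology of Cuntz--Krieger algebras \cite{GM}, and the $K$-homology of many boundary crossed products of hyperbolic groups \cite{EN} and of Ruelle algebras \cite{Ger}. For graph algebras, Crisp \cite{Crisp} obtained commutators of finite rank.

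The known negative results concern Schatten ideals. Douglas and Voiculescu \cite{DV} showed that the dimension of a sphere bounds the summability of its fundamental class from below. Goffeng and Mesland \cite{GM} deduced that $\bigoplus_jC(S^{2j-1})$ has a class which is not finitely summable. Puschnigg \cite{Pus} found obstructions to finite summability over the group rings of higher rank lattices. To our knowledge, no class without a $\theta$-summable representative has been found.

\subsection*{Motivation}
Goffeng and Usachev \cite{GU} extended Connes' trace formula to general weak ideals, and integration in these ideals has been developed further by Ponge and Tian \cite{PT}. One purpose of \cite{GU} was to treat spectral triples of logarithmic growth on purely infinite $C^*$-algebras, where Theorem~\ref{connes} excludes finite summability. That paper ends by asking for an index theory of such triples in terms of residues and singular traces. Two existence questions determine how far this programme can reach.

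(i) Is every $K$-homology class $\theta$-summable? If not, does some larger ideal suffice, at least when the ideal may depend on the algebra?

(ii) On a purely infinite algebra, which classes come from a spectral triple of logarithmic growth with a residue formula for its index?

\subsection*{Main results}
Our main result gives a negative answer to both parts of (i).

\begin{thm}
\label{main}
There is a unital, finitely generated, residually finite-dimensional $C^*$-algebra $A$ with the following property. For every compact operator $T$ and every $i\in\{0,1\}$ there is a class $x\in K^i(A)$ such that, for all ideals $\cJ$,
$$x\text{ is $\cJ$-summable}\quad\Longrightarrow\quad T\in\cJ .$$
In particular, $A$ has even and odd classes that are represented by no $\theta$-summable Fredholm module and by no $\theta$-summable spectral triple, on any dense subalgebra.
\end{thm}

The difficulty lies in the freedom to choose the dense subalgebra. A class can have slowly decaying commutators with a given set of generators and finite rank commutators with a small perturbation of them (Example~\ref{circles}). We use property~(T) to encode tori of all dimensions in finitely many generators, so that their coordinates can be recovered from every nearby tuple. The recovered coordinates commute exactly, because they lie in commutative corners. A torus of large dimension has a Dirac operator with a large spectral gap, and this lets us add up the fundamental classes with arbitrary multiplicities. The use of property~(T) to separate finite-dimensional representations uniformly goes back to Voiculescu \cite{VoiT} and Wassermann \cite{Was}.

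For Kirchberg algebras, that is, separable, nuclear, simple, purely infinite $C^*$-algebras, the answer to (ii) is that all classes do. When the commutators have finite rank, the Chern character is, up to the usual constants,
$$\ch(a)=\tfrac12\Tr(\gamma F[F,a])\ \text{(even case)},\qquad \ch(a,b)=\Tr(a[F,b])\ \text{(odd case)}.$$

\begin{thm}
\label{kirchberg}
Let $A$ be a unital Kirchberg algebra and $X$ a countable set of even or odd $K$-homology classes of $A$. There is a dense unital $*$-subalgebra $\cA\subseteq A$ such that each $x\in X$ is represented by a spectral triple $(\cA,\cH,D)$, with $D$ invertible, having the following properties.
\begin{enumerate}
\item The commutator $[\sign D,a]$ has finite rank for all $a\in\cA$.
\item $D^{-1}\in\Lw$ for $\varphi(t)=1/\log(\e+t)$.
\item For $a,b\in\cA$ we have, according to the parity of $x$,
$$\ch(a)=\res_{t=0}\frac{\Tr(\gamma a\,\e^{-t|D|})}{t},\qquad \ch(a,b)=\res_{t=0}\Tr\big(a[D,b]\e^{-t|D|}\big).$$
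Here the traces converge for large $\Re t$ and extend meromorphically to $\C$.
\end{enumerate}
\end{thm}

The growth rate in (2) is optimal (Remark~\ref{sharp}). The closest earlier result is Crisp's, which gives (1) for graph algebras. Theorem~\ref{kirchberg} needs neither a presentation of $A$ nor the universal coefficient theorem. Its dense subalgebra comes from the classification theorem, so it does not replace the results of \cite{Crisp,EN,Ger,GM} on natural subalgebras. Nor does it give a formula for the particular dampened Dirac operators of \cite[Section 10]{GU}.

The algebra in Theorem~\ref{main} is not nuclear. One might hope to prove $\theta$-summability for all nuclear algebras by approximating them with subalgebras of finite dimension in the sense of Winter and Zacharias \cite{WZ}. Algebras admitting such approximations are said to have \emph{locally finite nuclear dimension}. Winter \cite{Win} pointed out that no separable nuclear $C^*$-algebra was known to lack this property, and we know of no later example. Commutative corners provide one.

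\begin{thm}
\label{nuclear}
There is a separable unital type~I $C^*$-algebra that does not have locally finite nuclear dimension. The group $C^*$-algebra of $\Z\wr\Z$ does not have it either.
\end{thm}

\subsection*{Organisation of the paper} $\,$

1. Section~\ref{sec:prel} fixes conventions and bounds an index pairing by a count of singular values, uniformly over all Fredholm modules.

2. In Section~\ref{sec:tori} we construct the algebra of Theorem~\ref{main} and show that its tori survive perturbation of the generators.

3. Theorem~\ref{main} is proved in Section~\ref{sec:main}.

4. Theorem~\ref{kirchberg} is proved in Sections~\ref{sec:finiterank} and~\ref{sec:residue}.

5. Section~\ref{sec:examples} exhibits a finitely presented group with a class that is not $\theta$-summable over the group ring, and proves Theorem~\ref{nuclear}.

\section{Preliminaries}
\label{sec:prel}

\subsection{Ideals and counting functions}
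Hilbert spaces are separable. An \emph{ideal} is a nonzero two-sided ideal of $\B(\cH)$ consisting of compact operators. Membership depends only on singular values, so an ideal makes sense on all Hilbert spaces at once and is closed under finite direct sums. If $K\in\cJ$ and $\mu(k,T)\leq\mu(k,K)$ for all large $k$, then $T\in\cJ$.

For compact $T$ and $s>0$ put
$$n_T(s):=\#\{k:\mu(k,T)>s\}=\min\{\rk R:\|T-R\|\leq s\}.$$
The second expression shows that
\begin{equation}
\label{subadd}
n_{T_1+T_2}(s_1+s_2)\leq n_{T_1}(s_1)+n_{T_2}(s_2),\qquad n_{XTX'}(cs)\leq n_T(s)
\end{equation}
whenever $c>0$ and $\|X\|\|X'\|\leq c$.

\subsection{Fredholm modules and spectral triples}
We refer to \cite{HR} for $K$-homology. An odd \emph{Fredholm module} $(\pi,\cH,F)$ over $A$ consists of a possibly non-unital representation $\pi$ and a self-adjoint unitary $F$ such that all $[F,\pi(a)]$ are compact. An even module also has a grading $\gamma$ that commutes with $\pi$ and anticommutes with $F$. We often omit $\pi$ from the notation.

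If $A$ is unital, every class has a representative in which $1-\pi(1)$ has finite rank. Indeed, one takes a cycle with a unital representation and makes its operator invertible after adding a finite-dimensional space on which $A$ acts as zero. In the same way, the operator $D$ of a spectral triple can be made invertible without changing its class or its summability.

The next standard estimate shows that a spectral triple with $D^{-1}\in\cJ$ defines a $\cJ$-summable class. In particular, the class of a $\theta$-summable spectral triple is $\theta$-summable.

\begin{lem}
\label{phase}
Let $D$ be self-adjoint with compact inverse, and put $F=\sign D$. If a bounded operator $a$ preserves the domain of $D$ and $[D,a]$ is bounded, then
$$\mu(2k,[F,a])\leq\|[D,a]\|\,\mu(k,D^{-1}),\qquad k\geq0.$$
\end{lem}

\begin{proof}
We may assume $\mu(k,D^{-1})>0$. Let $R=1/\mu(k,D^{-1})$, let $E_\pm$ be the spectral projection for $\pm D\geq R$, and put $E=E_++E_-$. Then $\rk(1-E)\leq k$. Comparing matrix elements in an eigenbasis gives
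$$E_+aE_-=\int_0^\infty\e^{-t|D|}E_+[D,a]E_-\e^{-t|D|}\,\mathrm{d}t .$$
Hence $\|E_+aE_-\|\leq\|[D,a]\|/(2R)$, and likewise for $E_-aE_+$. The operator $E[F,a]E=2(E_+aE_--E_-aE_+)$ therefore has norm at most $\|[D,a]\|/R$. It differs from $[F,a]$ by an operator of rank at most $2k$.
\end{proof}

\subsection{An index estimate}
It is essential that the constants in the following lemma do not depend on the Fredholm module.

\begin{lem}
\label{index}
Let $B$ be a $C^*$-algebra generated by a finite set $Y$, and let $\xi\in K_i(B)$. There are $C,\delta>0$ such that every Fredholm module $(\pi,\cH,F)$ of parity $i$ over $B$ satisfies
$$|\langle[\pi,\cH,F],\xi\rangle|\leq C\sum_{y\in Y}n_{[F,\pi(y)]}(\delta).$$
\end{lem}

\begin{proof}
Adjoin a new unit to $B$ and extend $\pi$ unitally to matrices over the resulting algebra $\tilde B$. If $i=1$, represent $\xi$ by a unitary $c\in M_m(\tilde B)$. The pairing is the index of $PcP$ on $P\cH^m$, where $P=(1+F)/2$. If $i=0$, write $\xi=[c]-[c_0]$ with a projection $c\in M_m(\tilde B)$ and a scalar projection $c_0$. As $F$ is invertible, $c_0$ contributes nothing, and the pairing is the index of $cFc:c\cH_+^m\to c\cH_-^m$.

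In both cases a vector $\eta$ in the kernel satisfies $\|[F,c]\eta\|\geq\|\eta\|$. A vector in the kernel of the adjoint satisfies the same inequality with $c^*$. So the modulus of the pairing is at most $n_{[F,c]}(1/2)$.

Choose a matrix $c'$ of $*$-polynomials in $Y$ with $\|c-c'\|\leq1/8$. By the Leibniz rule, $[F,c']$ is a sum of at most $r$ terms $X[F,\pi(y)]X'$ with $y\in Y\cup Y^*$ and $\|X\|\|X'\|\leq R$. The numbers $r,R\geq1$ depend only on the polynomials. By \eqref{subadd},
$$n_{[F,c]}(1/2)\leq n_{[F,c']}(1/4)\leq r\max_{y\in Y}n_{[F,\pi(y)]}\big(1/(4rR)\big).\qedhere$$
\end{proof}

\begin{example}
\label{circles}
Let $X\subseteq\C$ be the union of $\{0\}$ and the boundaries of a sequence of disjoint closed discs in $\C\setminus\{0\}$ shrinking to $0$. Taking the Hardy module of the $N$th circle with multiplicity $m_N$ defines a class in $K^1(C(X))$. If $m_N$ grows quickly, Lemma~\ref{index} forces the singular values of $[F,z]$ to decay as slowly as we please, in every representative.

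Nevertheless, the commutators have finite rank on a dense subalgebra: take the functions that are constant near $0$ and are trigonometric polynomials on each circle. A small perturbation of $z$ collapses all but finitely many circles. For the same reason, the sum of the fundamental classes on $\bigoplus_jC(S^{2j-1})$ is $\theta$-summable.
\end{example}

\section{Tori that survive perturbation}
\label{sec:tori}

\subsection{The algebra}
Let $\Gamma=SL_3(\Z)$, with a finite symmetric generating set $\Sigma$. This group has property~(T) \cite[Chapter 1]{BHV}. Thus there is $\kappa\in(0,1)$ such that for every unitary representation $\rho$ of $\Gamma$,
\begin{equation}
\label{gap}
\mathrm{spec}\Big(\frac1{|\Sigma|}\sum_{s\in\Sigma}\rho(s)\Big)\subseteq[-1,1-\kappa]\cup\{1\},
\end{equation}
and the eigenspace for $1$ consists of the invariant vectors.

Let $p_1<p_2<\cdots$ be the primes. The action of $\Gamma$ on the projective plane over $\mathbb F_{p_j}$ is doubly transitive. The functions of mean zero on this plane therefore form an irreducible unitary representation $(\sigma_j,V_j)$, of dimension $d_j=p_j^2+p_j$. By Bertrand's postulate,
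$$d_j<d_{j+1}\leq4d_j .$$
In particular, the $\sigma_j$ are pairwise inequivalent. Fix linear isometries $w_j:V_j\to V_{j+1}$.

Partition the positive integers into consecutive intervals $I_1,I_2,\dots$ with $|I_N|=N$. Label the coordinates of the torus $\T^N$ as $z_j$, $j\in I_N$, and put
$$W_N:=\bigoplus_{j\in I_N}V_j,\qquad A_N:=C(\T^N,\B(W_N)).$$

\begin{dfn}
Let $A\subseteq\prod_NA_N$ be the $C^*$-algebra generated by the elements $u_s$ ($s\in\Sigma$), $v$ and $w$ whose $N$th components are, respectively,
$$\bigoplus_{j\in I_N}\sigma_j(s),\qquad\bigoplus_{j\in I_N}z_j1_{V_j},\qquad\sum_{j,\,j+1\in I_N}w_j .$$
\end{dfn}

The $u_s$ and $v$ are unitaries, and $w$ is a partial isometry. Evaluations at the points of the tori form a faithful family of finite-dimensional representations of $A$.

\subsection{The algebra of perturbations}
Put $\epsilon=\kappa/100$. Let $\Lambda$ be the set of tuples $\lambda=((u_s')_{s\in\Sigma},v',w')$ in $A$ whose entries lie within $\epsilon$ of the corresponding entries of $\lambda_0=((u_s)_{s\in\Sigma},v,w)$. Let
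$$B\subseteq\ell^\infty(\Lambda,A)$$
be the $C^*$-algebra generated by the finitely many coordinate functions $\hat u_s,\hat v,\hat w$. We regard $A$ as the constant functions in $\ell^\infty(\Lambda,A)$, so each generator of $B$ is within $\epsilon$ of the corresponding generator of $A$.

Evaluation at $\lambda$ is a $*$-homomorphism $\mathrm{ev}_\lambda:B\to A$. The map $\lambda\mapsto\mathrm{ev}_\lambda(b)$ is continuous when $b$ is a $*$-polynomial in the generators, and hence for all $b\in B$. Since $\Lambda$ is convex, all the $\mathrm{ev}_\lambda$ are homotopic.

Let $\bar V_j$ and $\bar W_N$ denote the conjugate Hilbert spaces. For an orthonormal basis $(f_k)$ of $V_j$, put
$$\eta_j:=d_j^{-1/2}\sum_kf_k\otimes\bar f_k\in V_j\otimes\bar V_j .$$
This unit vector does not depend on the basis. For $j\in I_N$, let $e_j\in(\prod_MA_M)\otimes\B(\bar W_N)$ be the element whose $N$th component is the constant projection onto $\C\eta_j$ and whose other components vanish. For $f\in C(\T^N)$, the product $fe_j$ is taken in the $N$th component.

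\begin{prop}
\label{lift}
Let $N\geq1$ and $j_0=\min I_N$. There is a $*$-homomorphism $\psi_N:C(\T^N)\to B\otimes\B(\bar W_N)$ such that
$$(\mathrm{ev}_{\lambda_0}\otimes\mathrm{id})(\psi_N(f))=fe_{j_0},\qquad f\in C(\T^N).$$
\end{prop}

\begin{proof}
Write $B_N=B\otimes\B(\bar W_N)$. An element of $\ell^\infty(\Lambda,A)\otimes\B(\bar W_N)$ is a function of the triples $(\lambda,M,z)$, $z\in\T^M$, with values in $\B(W_M\otimes\bar W_N)$. Its norm is the supremum norm. Operators on a summand of $\bar W_N$ are extended by zero.

\emph{Step 1: the projections.} For $j\in I_N$ put
$$h_j=\frac1{|\Sigma|}\sum_su_s\otimes\bar\sigma_j(s),\qquad\hat h_j=\Re\Big(\frac1{|\Sigma|}\sum_s\hat u_s\otimes\bar\sigma_j(s)\Big)\in B_N .$$
Both are self-adjoint, and $\|\hat h_j-h_j\|\leq\epsilon$. By \eqref{gap}, the spectrum of $h_j$ lies in $[-1,1-\kappa]\cup\{1\}$. By Schur's lemma, its spectral projection at $1$ is $e_j$.

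The circle $|\zeta-1|=\kappa/2$ has distance at least $\kappa/2$ from the spectrum of $h_j$, and at least $\kappa/4$ from that of $\hat h_j$. Let $\hat e_j$ be the spectral projection of $\hat h_j$ for the interior of this circle. It belongs to $B_N$ because the circle does not enclose $0$. The resolvent identity gives
\begin{equation}
\label{close}
\|\hat e_j-e_j\|\leq\frac\kappa2\cdot\frac2\kappa\cdot\epsilon\cdot\frac4\kappa=\frac1{25}.
\end{equation}
Consequently $\hat e_j(\lambda,M,z)$ has rank one if $M=N$ and vanishes otherwise. Every element of $\hat e_jB_N\hat e_j$ is thus pointwise a scalar multiple of $\hat e_j$, so this corner is commutative.

\emph{Step 2: the coordinates.} Let $c_j=\hat e_j(\hat v\otimes1)\hat e_j$. We have $e_j(v\otimes1)e_j=z_je_j$, so \eqref{close} gives
$$\|c_j-z_je_j\|\leq\epsilon+\tfrac2{25}\leq\tfrac1{10}.$$
At every point with $M=N$, the value of $c_j$ is therefore $\hat e_j$ times a scalar of modulus at least $9/10$. Hence $c_j$ is invertible in the corner $\hat e_jB_N\hat e_j$. Let $\hat z_j=c_j|c_j|^{-1}$ be its unitary part there.

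\emph{Step 3: the links.} For $j,j+1\in I_N$ let $t_j=\hat e_{j+1}(\hat w\otimes\bar w_j)\hat e_j$. As in Step 2, this is within $1/10$ of $e_{j+1}(w\otimes\bar w_j)e_j$. Moreover,
$$\langle(w_j\otimes\bar w_j)\eta_j,\eta_{j+1}\rangle=(d_j/d_{j+1})^{1/2}\geq\tfrac12 .$$
So at every point with $M=N$, the value of $t_j$ is a map between the one-dimensional ranges of $\hat e_j$ and $\hat e_{j+1}$, of norm at least $2/5$. It follows that $t_j^*t_j$ is invertible in $\hat e_jB_N\hat e_j$. The element $r_j=t_j(t_j^*t_j)^{-1/2}\in B_N$ satisfies $r_j^*r_j=\hat e_j$ and $r_jr_j^*=\hat e_{j+1}$.

\emph{Step 4: the torus.} Put $R_{j_0}=\hat e_{j_0}$ and $R_j=r_{j-1}\cdots r_{j_0}$ for the other $j\in I_N$. The elements $R_j^*\hat z_jR_j$ are $N$ unitaries of the commutative algebra $\hat e_{j_0}B_N\hat e_{j_0}$. They define $\psi_N$ by $\psi_N(z_j)=R_j^*\hat z_jR_j$.

At $\lambda_0$ we have $\hat e_j=e_j$ and $\hat z_j=z_je_j$. Since $z_j$ is a scalar function, $R_j^*\hat z_jR_j$ evaluates to $z_je_{j_0}$.
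\end{proof}

\begin{rem}
The same $\epsilon$ works for all $N$. The products $R_j$ may be far from their unperturbed values, but the proof uses only the exact relations between them. Commutativity is not obtained by correcting an approximate relation. It is forced by the rank of $\hat e_{j_0}$.
\end{rem}

\section{Classes that are not summable}
\label{sec:main}

\subsection{Sums of fundamental classes}
Write $z_j=\e^{\mathrm{i}\vartheta_j}$. Let $\gamma_j$, $j\in I_N$, be anticommuting self-adjoint unitaries acting irreducibly on a finite-dimensional space $S_N$. On $L_2(\T^N,S_N)$ consider
$$D_N:=\sum_{j\in I_N}\gamma_j\Big(-\mathrm{i}\frac{\partial}{\partial\vartheta_j}+\frac12\Big),\qquad F_N:=\sign D_N,$$
with the usual grading if $N$ is even. This is a bounded perturbation of the flat Dirac operator, so $F_N$ represents the fundamental class of $\T^N$. In particular there is $\beta_N\in K_N(C(\T^N))$ with $\langle[F_N],\beta_N\rangle=1$; one may take the Bott class of a coordinate ball, with the appropriate sign.

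The eigenvalues of $D_N^2$ are $\sum_j(k_j+\frac12)^2\geq N/4$, where $k_j\in\Z$. Also $\|[D_N,z_j]\|=1$. Lemma~\ref{phase} with $k=0$ yields
\begin{equation}
\label{small}
\|[F_N,z_j]\|\leq2N^{-1/2}.
\end{equation}

\begin{lem}
\label{sum}
Let $i\in\{0,1\}$, and let $m_N\geq0$ be arbitrary integers, indexed by $N\equiv i \pmod 2$. Put $\xi_N:=(\psi_N)_*\beta_N\in K_i(B)$. There is $x\in K^i(A)$ such that
$$\langle\mathrm{ev}_\lambda^*x,\xi_N\rangle=m_N$$
for all such $N$ and all $\lambda\in\Lambda$.
\end{lem}

\begin{proof}
Let $A$ act through its components on
$$\cH=\bigoplus_{N\equiv i}L_2(\T^N,S_N)\otimes W_N\otimes\C^{m_N},\qquad F=\bigoplus_{N\equiv i}F_N\otimes1\otimes1 .$$
The operator $F$ commutes with $u_s$ and $w$. The $N$th summand of $[F,v]$ is a finite direct sum of operators $[F_N,z_j]$. It is compact, and by \eqref{small} its norm tends to zero, whatever $m_N$ is. Hence $[F,v]$ is compact and we have a Fredholm module over $A$. Let $x$ be its class.

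By homotopy invariance we may take $\lambda=\lambda_0$. Tensor the module with $\bar W_N$ and pull it back along $f\mapsto fe_{j_0}$. The result is the sum of $m_N$ copies of the module of $F_N$ and a module with zero representation. The claim now follows from Proposition~\ref{lift}.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{main}]
Throughout, $N\equiv i\pmod2$. Apply Lemma~\ref{index} to $B$, its generators $\hat u_s,\hat v,\hat w$ and the class $\xi_N$. This gives constants $C_N,\delta_N$. The inequality of that lemma persists when $\delta$ is decreased, so we may assume that $\delta_N$ decreases strictly to zero. These constants are fixed before any $K$-homology class is chosen.

Given $T$, choose integers
$$m_N\geq C_N\,n_T(\delta_{N+2}),$$
and let $x$ be the class of Lemma~\ref{sum}.

Suppose that $(\pi,\cH,F)$ is any representative of $x$ with $[F,\pi(a)]\in\cJ$ for a dense set of $a\in A$. There is $\lambda\in\Lambda$ with all its entries in this set. Let $K\in\cJ$ be the direct sum of the commutators of $F$ with these finitely many entries. Lemma~\ref{index}, applied to $(\pi\circ\mathrm{ev}_\lambda,\cH,F)$, gives $m_N\leq C_Nn_K(\delta_N)$. For $\delta_{N+2}\leq s\leq\delta_N$ we conclude that
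$$n_K(s)\geq n_K(\delta_N)\geq n_T(\delta_{N+2})\geq n_T(s).$$
So $n_K(s)\geq n_T(s)$ for all small $s$. Thus $\mu(k,K)\geq\mu(k,T)$ for all large $k$, and $T\in\cJ$.

For the last assertion take $\mu(k,T)=1/\log\log(k+16)$, and use Lemma~\ref{phase} for spectral triples.
\end{proof}

\begin{rem}
Only the index pairings of $x$ were used. The conclusion therefore holds for every class whose index map $K_i(A)\to\Z$ is a nonzero integer multiple of that of $x$.
\end{rem}

\section{Finite rank commutators on Kirchberg algebras}
\label{sec:finiterank}

We now turn to Theorem~\ref{kirchberg}. In this section $A$ and $B$ denote general unital separable nuclear $C^*$-algebras. We first enlarge the algebra until it has room for the perturbations we need, and then return to the original algebra by classification.

\begin{dfn}
A \emph{system} over $B$ is a sequence of even or odd Fredholm modules $(\pi_m,\cH_m,F_m)_{m\geq1}$ such that each $[F_m,\pi_m(1)]$ has finite rank. An element $b\in B$ is \emph{tame} if $[F_m,\pi_m(b)]$ has finite rank for every $m$.
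\end{dfn}

The tame elements form a unital $*$-subalgebra.

\begin{lem}
\label{cone}
Given a system over $A$, there are a unital separable nuclear $C^*$-algebra $B$, a unital homotopy equivalence $A\to B$, and a system over $B$ which pulls back to the given one and whose tame elements are dense.
\end{lem}

\begin{proof}
Let $\cK_m$ consist of the compact operators $k=\pi_m(1)k\pi_m(1)$ on $\cH_m$, required to commute with the grading in the even case. Let $\cK$ be their $c_0$-direct sum, and put $\pi=\bigoplus\pi_m$. Define $B$ to be the algebra of pairs $(a,f)$, where $a\in A$ and $f:[0,1]\to\pi(a)+\cK$ is norm continuous with $f(0)=\pi(a)$.

This is an extension of $A$ by $C_0((0,1],\cK)$, so it is separable and nuclear. The inclusion of $A$ by constant paths is unital. It is a homotopy equivalence, by means of $f\mapsto f(s\,\cdot)$, $0\leq s\leq1$. Letting $(a,f)$ act on $\cH_m$ by $f(1)$ extends the system to $B$.

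Fix $(a,f)\in B$ and $\epsilon>0$. Write $T_m=f(1)|_{\cH_m}$ and $q_m=\pi_m(1)$, and put
$$T_m'=\tfrac12q_m(T_m+F_mT_mF_m)q_m .$$
The middle factor commutes with $F_m$, so $[F_m,T_m']$ has finite rank. Also $T_m'-T_m=\frac12q_m[F_m,T_m]F_mq_m$ belongs to $\cK_m$. Choose a finite rank $R_m\in\cK_m$ such that $k_m=T_m'-T_m-R_m$ has norm at most $\epsilon/m$. Then $k=\bigoplus k_m\in\cK$. The element $(a,t\mapsto f(t)+tk)$ acts on $\cH_m$ as $T_m'-R_m$, so it is tame. It lies within $\epsilon$ of $(a,f)$.
\end{proof}

The second enlargement is due to Kumjian. Fix a faithful unital representation $\rho$ of $B$ on a Hilbert space $V$ whose image contains no nonzero compact operator. Let $\cT$ be the Toeplitz--Pimsner algebra of the correspondence $V\otimes B$, with left action $\rho\otimes1$. It is the universal $C^*$-algebra generated by a unital copy of $B$ and elements $s(\xi)$, linear in $\xi\in V$, subject to
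\begin{equation}
\label{toeplitz}
s(\xi)^*s(\eta)=\langle\xi,\eta\rangle1,\qquad b\,s(\xi)=s(\rho(b)\xi).
\end{equation}
The inclusion $B\to\cT$ is a $KK$-equivalence \cite[Theorem 4.4]{Pim97}. The algebra $\cT$ coincides with the Cuntz--Pimsner algebra and is simple and purely infinite \cite{Kum}. It is nuclear because $B$ is \cite[Theorem 7.2]{Kat}. So $\cT$ is a unital Kirchberg algebra.

\begin{lem}
\label{extend}
After adding degenerate modules, a system over $B$ extends to a system over $\cT$ for which every $s(\xi)$ is tame.
\end{lem}

\begin{proof}
We treat each module $(\pi,\cH,F)$ separately. On $\cH_0=\C^2\otimes\ell^2(\N)$ take anticommuting self-adjoint unitaries $F_0$ and $\gamma_0$ acting on the first factor. Put
$$\cH'=\cH\oplus(V\otimes\cH_0),\quad\pi'=\pi\oplus(\rho\otimes1),\quad F'=F\oplus(1\otimes F_0),$$
and $\gamma'=\gamma\oplus(1\otimes\gamma_0)$ in the even case. The added summand is degenerate.

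Since $\cH_0$ has infinite multiplicity, there is an isometry $J:\cH'\to\cH_0$ with $JF'=F_0J$, and with $J\gamma'=\gamma_0J$ in the even case. Define $J_\xi\in\B(\cH')$ by $J_\xi\zeta=\xi\otimes J\zeta$. This operator commutes with $F'$ and with the grading, and
$$J_\xi^*J_\eta=\langle\xi,\eta\rangle,\qquad\pi'(b)J_\xi=J_{\rho(b)\xi}.$$
Thus $\pi'(s(\xi)):=J_\xi\pi'(1)$ satisfies \eqref{toeplitz} on $\pi'(1)\cH'$ and extends $\pi'$ to $\cT$. Finally, $[F',\pi'(s(\xi))]=J_\xi[F',\pi'(1)]$ has finite rank.
\end{proof}

\begin{prop}
\label{finiterank}
Every countable set of $K$-homology classes of a unital Kirchberg algebra $A$ is represented by a system whose tame elements are dense.
\end{prop}

\begin{proof}
Represent the classes $x_m$ by a system and apply Lemmas~\ref{cone} and~\ref{extend}. We obtain a unital Kirchberg algebra $\cT$, a unital $*$-homomorphism $\iota:A\to\cT$ that is a $KK$-equivalence, and a system over $\cT$ whose classes $\tilde x_m$ satisfy $\iota^*\tilde x_m=x_m$. Its tame elements include all $s(\xi)$ and a dense subalgebra of $B$, so they are dense in $\cT$.

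By the Kirchberg--Phillips theorem, a $KK$-equivalence between unital Kirchberg algebras that preserves the class of the unit is induced by an isomorphism \cite{Phi}, \cite[Theorem 8.4.1]{Ror}. Let $\alpha:A\to\cT$ be an isomorphism with $[\alpha]=[\iota]$. Pulling the system back by $\alpha$ proves the proposition.
\end{proof}

\section{Logarithmic spectral triples and residues}
\label{sec:residue}

\subsection{A length operator}
The following construction is a form of the word length filtration used in \cite{C89,VoiQ}.

\begin{lem}
\label{length}
Let $(\pi,\cH,F)$ be a Fredholm module. Let $\cA$ be the algebra generated by self-adjoint elements $a_1,a_2,\dots$ whose commutators with $F$ have finite rank. There is a self-adjoint operator $L$, with spectrum in $\{1,2,\dots\}$ and commuting with $F$ and the grading, such that the projections $E_n=\chi_{[0,n]}(L)$ satisfy $\rk E_n\leq9^n$, and for every $a\in\cA$:
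\begin{enumerate}
\item $a$ preserves the domain of $L$, and $[L,a]$ is bounded;
\item $[F,a]=E_n[F,a]E_n$ for some $n$.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $\cA$ has countable dimension. Choose vectors $\zeta_1,\zeta_2,\dots$ whose linear span is dense in $\cH$ and contains the ranges of all $[F,a]$, $a\in\cA$. Let $\mathcal C$ be the algebra generated by $F$ and the grading, so $\dim\mathcal C\leq4$. Put $\cH^{(0)}=0$ and
$$\cH^{(n)}=\mathcal C\Big(\C\zeta_n+\cH^{(n-1)}+\sum_{j=1}^na_j\cH^{(n-j)}\Big).$$
Then $\dim\cH^{(n)}\leq4(1+2\sum_{k<n}\dim\cH^{(k)})$. By induction, $1+2\sum_{k\leq n}\dim\cH^{(k)}\leq9^n$. Let $L$ be multiplication by $n$ on $\cH^{(n)}\ominus\cH^{(n-1)}$.

Since $a_j$ is self-adjoint and $a_j\cH^{(n)}\subseteq\cH^{(n+j)}$, its block matrix with respect to the eigenspaces of $L$ has finitely many nonzero diagonals. The same is then true of every $a\in\cA$. Each diagonal is bounded, and commutation with $L$ multiplies the $k$th one by $k$. This gives (1). Property (2) follows from the choice of the $\zeta_n$, applied to $a$ and $a^*$.
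\end{proof}

\subsection{The residue formula}

\begin{proof}[Proof of Theorem~\ref{kirchberg}]
Take the system of Proposition~\ref{finiterank}. Let $\cA$ be generated by $1$ and a sequence of self-adjoint tame elements that is dense in the self-adjoint part of $A$. Fix one module $(\pi,\cH,F)$ of the system and let $L$ be as in Lemma~\ref{length}. Then $\e^{-tL}$ is of trace class for $\Re t>\log9$.

\emph{The even case.} Put $D=LF$. Then $[D,a]=[L,a]F+L[F,a]$ is bounded, and (1) and (2) hold. Since $F$ commutes with $L$ and anticommutes with $\gamma$,
$$\Tr(\gamma a\,\e^{-tL})=\tfrac12\Tr(\gamma F[F,a]\e^{-tL}).$$
By Lemma~\ref{length}(2), the right side is a polynomial in $\e^{-t}$. Its value at $t=0$ is $\ch(a)$.

\emph{The odd case.} Let $A$ and $L$ act diagonally on $\bigoplus_{k\in\Z}\cH$. Let $M$ act on the $k$th summand as $k+F/2$, and put
$$\tilde F=\sign M,\qquad D=M+L\tilde F .$$
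Then $\sign D=\tilde F$ and $|D|=|M|+L$. The operator $\tilde F$ equals $F$ for $k=0$ and is scalar on every other summand. So it represents the same class as $F$, and (1) holds. There are at most $(2n+1)9^n$ eigenvalues of $|D|$ in $[0,n]$, which gives (2). For $b\in\cA$ the commutator
\begin{equation}
\label{comm}
[D,b]=\tfrac12[F,b]+[L,b]\tilde F+L[\tilde F,b]
\end{equation}
is bounded, and its last term lives on the summand $k=0$.

On either eigenspace of $F$, the numbers $k+F/2$ run through $\Z+\frac12$. Hence, as operators on $\cH$,
$$\sum_k\e^{-t|k+F/2|}=\frac1{\sinh(t/2)},\qquad\sum_k\sign(k+F/2)\,\e^{-t|k+F/2|}=0 .$$
For $\Re t>\log9$, inserting these identities in \eqref{comm} yields
$$\Tr\big(a[D,b]\e^{-t|D|}\big)=\frac{\Tr_\cH(a[F,b]\e^{-tL})}{2\sinh(t/2)}+\e^{-t/2}\,\Tr_\cH\big(aL[F,b]\e^{-tL}\big).$$
Both traces on the right are polynomials in $\e^{-t}$. The residue at $t=0$ is $\Tr_\cH(a[F,b])=\Tr(a[\tilde F,b])=\ch(a,b)$.
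\end{proof}

\begin{rem}
\label{sharp}
Logarithmic growth cannot be improved, by a known strengthening of Theorem~\ref{connes} (compare \cite{C89,VoiQ}). Suppose that $\cH$ is infinite-dimensional, that $1-\pi(1)$ has finite rank, and that $\mu(k,D^{-1})=o(1/\log k)$. Then $\e^{-t|D|}$ is Hilbert--Schmidt for all $t>0$. Comparing matrix elements gives
$$\|[\e^{-t|D|},a]\|_2\leq\sqrt2\,t\,\|[D,a]\|\,\|\e^{-t|D|}\|_2 .$$
Every limit point as $t\to0$ of the functionals $\Tr(a\e^{-2t|D|})/\Tr(\e^{-2t|D|})$ is therefore a tracial state. A Kirchberg algebra has none.
\end{rem}

\section{Examples from noncommutative geometry}
\label{sec:examples}

\subsection{A finitely presented group}
Discrete groups are a principal source of $\theta$-summable modules \cite[IV.9]{C94}, and there the dense subalgebra is prescribed to be the group ring. In this setting $\theta$-summability already fails for
$$G=\langle a,t,h\mid(tat^{-1})a(tat^{-1})^{-1}=a^2,\ ah=ha\rangle .$$
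The subgroup $G_0=\langle a,t\rangle$ is the Baumslag--Gersten group, in which $H=\langle a\rangle\cong\Z$ is very strongly distorted \cite{Gersten}.

\begin{prop}
There is a class in $K^0(C^*_r(G))$ which has no representative satisfying $\mu(k,[F,g])=O(\log^{-1/2}k)$ for all $g\in G$.
\end{prop}

\begin{proof}
We use the cycle attached to an action on a tree, as in \cite{Pim86}. The group $G$ is an HNN extension of $G_0$ over $H$, with stable letter $h$. Its Bass--Serre tree has vertex set $G/G_0$ and, for each coset $gH$, an edge from $gG_0$ to $ghG_0$.

Complete $\C G$ to a Hilbert $C^*(H)$-module, on which $C^*_r(G)$ acts from the left. It is a direct sum of copies of $C^*(H)$ indexed by the edges. Let $P$ project onto the summands whose edges point away from the vertex $o=G_0$. Then $gPg^{-1}-P$ is supported on the finitely many edges between $o$ and $go$. So $P$ defines a class in $KK^1(C^*_r(G),C^*(H))$. Let $x$ be its product with the Hardy class in $K^1(C^*(H))$.

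The subgroup $\langle a,h\rangle\cong\Z^2$ preserves the line through the vertices $h^ko$. Restricted to this subgroup, the edges off the line give a degenerate cycle. The edges on the line give $\ell^2(\Z)\otimes C^*(H)$ with the Hardy projection. Hence $x$ restricts to the exterior product of two Hardy classes, and it pairs to $\pm1$ with the Bott class $\beta\in K_0(C(\T^2))$.

Put $E_0=1$ and $E_{k+1}=2^{E_k}$. The first relation gives
$$a^{E_{k+1}}=(ta^{E_k}t^{-1})\,a\,(ta^{E_k}t^{-1})^{-1}.$$
By induction, $a^{E_k}$ is a word of length at most $\ell_k=6\cdot2^k-5$. The homomorphism $C(\T^2)\to C^*_r(G)$ defined by the pair $(a^{E_k},h)$ sends $\beta$ to a class whose pairing with $x$ is $\pm E_k$.

For a representative of $x$, let $n(s)$ be the maximum of $n_{[F,g]}(s)$ over $g=a,t,h$. Lemma~\ref{index} for $C(\T^2)$, the Leibniz rule and \eqref{subadd} give
$$E_k\leq2C\,\ell_k\,n(\delta/\ell_k),$$
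with $C$ and $\delta$ independent of $k$. The stated decay would imply $\log n(s)=O(s^{-2})$ as $s\to0$, and so $\log E_k=O(4^k)$. This is false.
\end{proof}

\subsection{A nuclear algebra without locally finite dimension}
A $C^*$-algebra has locally finite nuclear dimension if, for each $\epsilon>0$, every finite subset lies within $\epsilon$ of a $C^*$-subalgebra of finite nuclear dimension. We use three facts from \cite[Section 2]{WZ}. Nuclear dimension does not increase under quotients, it does not increase on passing to hereditary subalgebras, and for a compact metrizable space $Z$ the nuclear dimension of $C(Z)$ is the covering dimension of $Z$.

Let
$$\Omega=\big\{y\in[-1,1]^{\N}:\ |y_{k+1}-y_k|\leq\tfrac1{k+1}\text{ for all }k\geq0\big\},$$
which is compact in the product topology. Let $A_0\subseteq\prod_{y\in\Omega}\B(\ell^2(\N))$ be generated by the constant unilateral shift $S$ and the element $b(y)=\mathrm{diag}(y_0,y_1,\dots)$. The matrix elements of every element of $A_0$ are continuous in $y$.

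\begin{proof}[Proof of Theorem~\ref{nuclear}]
The projection $e=1-SS^*$ has rank one at each $y$. So $eA_0e$ is commutative, and the ideal generated by $e$ is of type~I. This ideal contains $[S,b]$, which is a weighted shift whose weights tend to zero uniformly in $y$. The quotient is therefore commutative, and $A_0$ is of type~I.

Put $\epsilon=1/10$. Let $B\subseteq A_0$ be a $C^*$-subalgebra containing elements $S_1$ and $b'$ within $\epsilon$ of $S$ and $b$. We may take $b'$ self-adjoint. We show that $B$ has infinite nuclear dimension.

The element $S_1^*S_1$ is invertible in $A_0$. So $B$ contains $1$ and the isometry $S'=S_1(S_1^*S_1)^{-1/2}$, and $\|S'-S\|\leq2\epsilon$. The projection $e'=1-S'S'^*$ is within $4\epsilon$ of $e$, and thus has rank one at each $y$. Every element of $e'Be'$ is therefore $e'$ times a scalar function of $y$. This function is continuous, as one sees by dividing the $(0,0)$ matrix elements. Hence $e'Be'\cong C(Z)$ for a compact metrizable quotient $Z$ of $\Omega$. It suffices to prove that $\dim Z=\infty$.

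For $T\geq1$ let $g_T\in C(Z)$ be the real function corresponding to
$$\frac1T\sum_{k=0}^{T-1}e'S'^{*k}b'S'^ke' .$$
Then $g_T(y)=T^{-1}\Tr(b'(y)Q(y))$, where $Q=\sum_{k<T}S'^ke'S'^{*k}$ is pointwise a projection of rank $T$. If $y_k=c$ for all $k\geq n$, the operator $b(y)-c$ has trace norm at most $2n$. For such $y$,
\begin{equation}
\label{tail}
|g_T(y)-c|\leq\epsilon+2n/T .
\end{equation}

Starting from $n_1=0$, choose integers recursively as follows. Given $n_j$, take $T_j>2n_j/\epsilon$. By uniform continuity, take $n_j'\geq n_j$ such that the values of $g_{T_j}$ at two sequences agreeing on $[0,n_j']$ differ by at most $\epsilon$. Then take $n_{j+1}$ with $\sum_{n_j'\leq k<n_{j+1}}(k+1)^{-1}\geq2$.

Fix $r\geq1$. For $c\in[-1,1]^r$, let $y(c)$ equal $c_j$ on $[n_j,n_j']$ for $j<r$, and $c_r$ from $n_r$ onwards. In the gaps, interpolate with increments proportional to $(k+1)^{-1}$. This defines a continuous map $[-1,1]^r\to\Omega$. Compare $y(c)$ with the sequence that agrees with it up to $n_j'$ and equals $c_j$ afterwards. By \eqref{tail},
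$$|g_{T_j}(y(c))-c_j|\leq3\epsilon,\qquad j=1,\dots,r.$$

Suppose $\dim Z<r$. Then $Z$ has a finite open cover of multiplicity at most $r$, on each member of which $g_{T_1},\dots,g_{T_r}$ oscillate by less than $1$. Pull this cover back to $[-1,1]^r$. Since $2-6\epsilon>1$, no member meets two opposite faces. This contradicts Lebesgue's covering theorem. As $r$ was arbitrary, the assertion about $A_0$ follows.

For the second assertion, represent $\Z\wr\Z$ on $\ell^2(\Z)$ for each $y\in\Omega$. The acting copy of $\Z$ is generated by the bilateral shift $u$. The lamp generator acts diagonally, by $-1$ at $k<0$ and by $\e^{\mathrm{i}y_k}$ at $k\geq0$. By functional calculus, the image of $C^*(\Z\wr\Z)$ under the product of these representations is generated by $u$, $b$ and the projection $q$ onto $\ell^2(\N)$. Its corner by $q$ is $A_0$.

Locally finite nuclear dimension passes to quotients. It also passes to corners, because a subalgebra that nearly contains $q$ contains a projection conjugate to $q$ by a unitary close to $1$. So $C^*(\Z\wr\Z)$ does not have this property.
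\end{proof}

We do not know whether every $K$-homology class of a separable nuclear $C^*$-algebra is $\theta$-summable. In the last proof the integers $T_j$ depend on the perturbation. The proof of Theorem~\ref{main} needs constants $C_N$ and $\delta_N$ that are independent of it. Property~(T) supplies this uniformity, but it also makes the algebra non-nuclear, as in \cite{Was}.

\end{document}
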